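\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[linktocpage]{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ch}{ch}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbf{P}}
\newcommand{\KM}{\mathbf{K}^{M}}
\newcommand{\KMW}{\mathbf{K}^{MW}}
\newcommand{\BGL}{B\mathrm{GL}}
\newcommand{\et}{\textup{\'et}}
\newcommand{\ca}[1]{\mathscr{#1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheoremstyle{citing}{}{}{\itshape}{}{\bfseries}{.}{ }{\thmnote{#3}}
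\theoremstyle{citing}
\newtheorem{cit}{}
\numberwithin{equation}{section}

\title[Projective modules in characteristic zero]{The classification of projective modules over polynomial rings and graded rings in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the finitely generated projective modules over an arbitrary $\N$-graded commutative $\Q$-algebra $A$ in terms of those over $A_0$. A module of rank $r$ is determined by its reduction to $A_0$ and by the components of weight at most $r$ of its class in relative $K$-theory, and these data can be prescribed freely. There is no hypothesis on the singularities or the dimension of $A$, and none on the rank.

In particular, all finitely generated projective modules over a polynomial ring over a local $\Q$-algebra are cancellative. We also obtain exact criteria for the existence of direct summands, and we show that over every $\Q$-algebra $R$, a projective $R[t]$-module is determined by its scalar extension to the ring of formal Laurent series in $t^{-1}$.
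\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Serre's problem asks for a description of the projective modules over a polynomial ring $R[t_1,\ldots,t_n]$. If $R$ is a regular ring containing a field, they are all extended from $R$, by the theorems of Quillen, Suslin, Lindel, and Popescu \cite{QUILLEN,SUSLIN,LINDEL,POPESCU}. For singular $R$ this fails, and the problem is to classify the modules which are not extended.

In characteristic zero the \emph{stable} classification is well understood, thanks to the work of Weibel \cite{WEIBEL} and of Corti\~nas, Haesemeyer, Walker, and Weibel \cite{NK,CONES}. Two questions separate it from a classification up to isomorphism. When are stably isomorphic modules isomorphic? And which classes in $K_0$ are represented by a module of a given rank? Lam's Hermite ring conjecture, studied by Sch\"appi in \cite{SCHAEPPI}, concerns the first question in the case where one of the two modules is free. We answer both questions completely for all $\Q$-algebras.

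All rings are commutative, and all projective modules are finitely generated and of constant rank. We write $\V_r(A)$ for the set of isomorphism classes of projective $A$-modules of rank $r$. Let $A=A_0\oplus A_1\oplus\ldots$ be an $\N$-graded $\Q$-algebra, for example a polynomial ring over $A_0$. For a projective $A$-module $P$ we put $P_0=P/A_+P$. The group
\[
K_0(A,A_+)=\ker\bigl(K_0(A)\to K_0(A_0)\bigr)
\]
is a $\Q$-vector space \cite{WEIBEL}. It is therefore the direct sum of the subspaces $K_0^{(i)}(A,A_+)$, $i\geq1$, on which the Adams operations $\psi^k$ act by $k^i$. We let $w_i(P)$ be the component of $[P]-[A\otimes_{A_0}P_0]$ in $K_0^{(i)}(A,A_+)$.

\begin{thm}\label{thm:classification}
Let $A$ be an $\N$-graded $\Q$-algebra and let $r\geq1$. Then the map
\[
\V_r(A)\longrightarrow \V_r(A_0)\times\bigoplus_{i=1}^rK_0^{(i)}(A,A_+),\qquad P\longmapsto\bigl(P_0,w_1(P),\ldots,w_r(P)\bigr)
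\]
is a bijection.
\end{thm}

Thus the exterior power operations $\lambda^i$ on $K_0(A)$ see every obstruction which is not already present over $A_0$. The following theorem makes this precise.

\begin{thm}\label{thm:cancellation}
Let $A$ be an $\N$-graded $\Q$-algebra, and let $P$ and $Q$ be projective $A$-modules of ranks $p\leq q$.
\begin{enumerate}
\item[(i)] We have $P\cong Q$ if and only if $P_0\cong Q_0$ and $[P]=[Q]$ in $K_0(A)$.
\item[(ii)] Let $V$ be a projective $A_0$-module of rank $r$ and let $x\in K_0(A)$ be a class which reduces to $[V]$. There exists a projective $A$-module $W$ with $W_0\cong V$ and $[W]=x$ if and only if $\lambda^i(x)=0$ for all $i>r$.
\item[(iii)] The module $P$ is a direct summand of $Q$ if and only if $P_0$ is a direct summand of $Q_0$ and $\lambda^i([Q]-[P])=0$ for all $i>q-p$.
\end{enumerate}
\end{thm}

If $R$ is a local $\Q$-algebra and $A=R[t_1,\ldots,t_n]$, then the conditions over $A_0$ are automatic. So $P\oplus W\cong Q\oplus W$ implies $P\cong Q$ for \emph{all} projective $A$-modules, and
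\[
\V_r(A)=\{x\in K_0(A)\mid x\text{ has rank }r\text{ and }\lambda^i(x)=0\text{ for }i>r\}.
\]

The groups in Theorem~\ref{thm:classification} have been computed in the two most important cases. In the following corollary, differential forms are taken over $\Q$, and $R^+$ denotes the seminormalization of $R_{\mathrm{red}}$.

\begin{cor}\label{cor:explicit}
Let $k$ be a field of characteristic zero and let $r\geq1$.
\begin{enumerate}
\item[(i)] If $R$ is essentially of finite type over $k$, then
\[
\V_r(R[t])\cong\V_r(R)\times\Bigl(\Bigl(R^+/R_{\mathrm{red}}\oplus\bigoplus_{i=1}^{r-1}H^i_{\mathrm{cdh}}(R,\Omega^i)\Bigr)\otimes_\Q t\Q[t]\Bigr).
\]
In particular, all projective $R[t]$-modules of rank $r$ are extended if and only if $R_{\mathrm{red}}$ is seminormal and $H^i_{\mathrm{cdh}}(R,\Omega^i)=0$ for $0<i<r$.
\item[(ii)] If $A$ is the homogeneous coordinate ring of a smooth projective variety $X\subseteq\PP^n_k$, then
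\[
\V_r(A)\cong A^+/A\oplus\bigoplus_{i=1}^{r-1}\bigoplus_{m\geq1}H^i\bigl(X,\Omega^i_X(m)\bigr).
\]
\end{enumerate}
\end{cor}

For $r=1$ the criterion in (i) is the theorem of Traverso and Swan \cite{SWAN_SEMI}. To illustrate (ii), let $A$ be the cone over a smooth cubic surface over $\Q$. Then $\V_r(A)\cong\Q^5$ for every $r\geq2$.

Sch\"appi \cite{SCHAEPPI} compares stably free modules over polynomial rings, Laurent polynomial rings, formal Laurent series rings, and the ring $R\langle t\rangle$ obtained from $R[t]$ by inverting the monic polynomials. One of his tools is Horrocks' Theorem, which detects free modules at infinity. Our classification shows that every module is detected there.

\begin{thm}\label{thm:laurent}
Let $R$ be a $\Q$-algebra and let $P$ and $Q$ be projective $R[t]$-modules. Then the following are equivalent:
\begin{enumerate}
\item[(i)] The modules $P$ and $Q$ are isomorphic;
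\item[(ii)] They become isomorphic over $R[t,t^{-1}]$;
\item[(iii)] They become isomorphic over $R\langle t\rangle$;
\item[(iv)] They become isomorphic over $R(\!(t^{-1})\!)$.
\end{enumerate}
\end{thm}

The earlier results on these questions which we know of concern either special rings, such as the monoid rings of Gubeladze \cite{GUBELADZE}, or ranks which are large compared to the dimension. If $R$ is noetherian of dimension $d$, then cancellation and splitting hold over $R[t]$ in ranks greater than $d$ by Plumstead \cite{PLUMSTEAD}; see \cite{BHATWADEKAR_ROY} and \cite[Chapter~VIII]{LAM} for several variables. Roitman \cite{ROITMAN} treated stably free modules of rank at least $d/2+1$ in positive characteristic. Rao \cite{RAO,RAO2} treated stably free modules of rank $d$, and of rank $2$ for $d=3$, when the factorial of the rank is invertible.

The special case of Theorem~\ref{thm:cancellation}(i) in which $Q$ is extended contains the Hermite ring conjecture for $\Q$-algebras. Since Sch\"appi has disproved that conjecture for general rings \cite{COUNTEREXAMPLE}, the hypothesis $\Q\subseteq A$ cannot be dropped from Theorems~\ref{thm:classification} and~\ref{thm:cancellation}.

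The proof of Theorem~\ref{thm:classification} uses $\A^1$-homotopy theory, although the modules in question are all homotopic to extended ones. The point is to apply that theory to the henselization $Y$ of an affine space along $\Spec A$. This scheme has the same vector bundles as $\Spec A$ and is a limit of smooth schemes, but it is no longer contractible onto the corresponding scheme $Y_0$ for $A_0$. The argument has three steps.
\begin{enumerate}
\item[(1)] A limit of curves with trivial \'etale cohomology also has trivial cohomology with coefficients in suitable contractions of a strictly $\A^1$-invariant torsion sheaf (\S\ref{section:discs}).
\item[(2)] The fibres of a henselized affine line are such limits. It follows that the pair $(Y,Y_0)$ has no cohomology in degrees $\geq2$ with coefficients in these torsion sheaves (\S\ref{section:henselian}). This is the key step. It applies to unstable homotopy sheaves because it does not require transfers on the coefficients.
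\item[(3)] The fibre of the Chern class map on $\BGL_r$ is simply connected, and its homotopy sheaves are torsion over $\Q(\sqrt{-1})$. So all obstructions beyond the Chern classes vanish (\S\ref{section:chern}).
\end{enumerate}

Step (3) rests on the work of Morel \cite{MOREL}, of Asok, Hoyois, and Wendt \cite{AHW}, and of Asok, Fasel, and Hopkins \cite{AFH}, and it follows the obstruction theoretic method of Asok and Fasel \cite{AF}. Step (1) is modelled on Suslin's rigidity theorem \cite{SUSLIN_RIGID}; the use of multiples of the hyperbolic form in this context appears in \cite{AD}. Henselian presentations by smooth algebras are used for stable $K$-theory in an argument of Bhatt and Lurie, see \cite[Appendix~A]{EHKSY}.

Theorem~\ref{thm:laurent} is an injectivity statement. A positive answer to the following question would turn it into a classification over formal Laurent series rings.

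\begin{question}
Let $R$ be a henselian local $\Q$-algebra. Is every projective $R(\!(t^{-1})\!)$-module a scalar extension of a projective $R[t]$-module?
\end{question}

\section{Torsion cohomology of discs}\label{section:discs}

We begin by fixing some terminology. A noetherian scheme is \emph{essentially smooth} if it is a cofiltered limit of smooth $\Q$-schemes along affine \'etale maps. All fields in \S\S\ref{section:discs}--\ref{section:chern} have finite transcendence degree over $\Q$, so they are essentially smooth. Sheaves and cohomology refer to the Nisnevich topology on smooth $\Q$-schemes unless we say otherwise. They extend to essentially smooth schemes by passing to the colimit.

A sheaf $M$ of abelian groups is \emph{strictly $\A^1$-invariant} if all its cohomology groups are $\A^1$-invariant. Its \emph{contraction} $M_{-1}$ sends $X$ to the kernel of the restriction $M(X\times\Gm)\to M(X\times1)$, and $M_{-c}$ is the $c$-fold contraction. We use the following facts from \cite[Chapters~2--7]{MOREL}.

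\begin{enumerate}
\item[(M1)] Strictly $\A^1$-invariant sheaves are closed under kernels, cokernels, and contraction, and contraction is exact. If $X$ is connected with function field $F$, then $M(X)\to M(F)$ is injective.

\item[(M2)] Let $Z\subseteq X$ be a closed immersion of essentially smooth schemes of codimension $c$. A trivialization of the normal bundle gives purity isomorphisms $H^j_Z(X,M)\cong H^{j-c}(Z,M_{-c})$. There is a natural decomposition
\[
H^j(\PP^1\times X,M)\cong H^j(X,M)\oplus H^{j-1}(X,M_{-1}),
\]
also with supports in a closed subset of $X$. For a rational point $z$ of $\PP^1_F$, the map $H^1_z(\PP^1_F,M)\to H^1(\PP^1_F,M)$ is bijective.

\item[(M3)] The sheaf $M_{-1}$ is the sheaf of homomorphisms $\KMW_1\to M$. For a unit $u$ and a section $\alpha$ of $M_{-1}$, the value $[u]\alpha$ of $\alpha$ on the symbol $[u]$ is the pullback of $\alpha$ along the graph of $u$. In particular $M_{-1}$ is a $\KMW_0$-module. With $h=1+\langle-1\rangle$ we have
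\[
[uv]=[u]+\langle u\rangle[v],\qquad [u^{-1}]=-\langle-1\rangle[u],\qquad [u^{2m}]=mh[u],\qquad\langle u^2\rangle=1.
\]

\item[(M4)] Let $X$ be connected of dimension one with function field $F$. A uniformizer $\pi$ at a closed point $x$ gives a residue map $\partial_x\colon M(F)\to M_{-1}(\kappa(x))$. Its kernel is $M(\ca O_{X,x})$, whose elements are called \emph{unramified} at $x$. It can be computed after henselizing at $x$, and $\partial_x([\pi]\alpha)=\alpha(x)$ for $\alpha\in M_{-1}(\ca O_{X,x})$. The group $H^1(X,M)$ is the cokernel of $M(F)\to\bigoplus_xM_{-1}(\kappa(x))$.

\item[(M5)] The cohomology of $M$ is computed by the Rost--Schmid complex. On a smooth surface $\Sigma$ over a field $F$, its last differential is as follows. A curve in $\Sigma$ with normalization $\iota\colon D\to\Sigma$ contributes the group $M_{-1}(F(D))$, twisted by the line bundle $\omega_D\otimes\iota^*\omega_\Sigma^{-1}$ through the action of units by $\langle u\rangle$. The differential is the sum, over the closed points $x\in D$, of the twisted residue at $x$ followed by a transfer from $\kappa(x)$ to $\kappa(\iota(x))$. The transfer is an isomorphism if the two fields agree.
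\end{enumerate}

To include formally real fields such as $\Q$, we need a class of sheaves which is slightly larger than the class of torsion sheaves.

\begin{dfn}
A strictly $\A^1$-invariant sheaf $M$ is \emph{almost torsion} if $M(F)$ is a torsion group for every field $F$ in which $-1$ is a square.
\end{dfn}

Since $M_{-1}(F)\subseteq M(F(t))$, the contractions of an almost torsion sheaf are almost torsion. The condition will only be used through the following lemma.

\begin{lemma}\label{lemma:powers}
Let $M$ be almost torsion, let $X$ be connected and essentially smooth, and let $\alpha\in M_{-1}(X)$. Then there exists an $n\geq1$ such that $[ug^n]\alpha=[u]\alpha$ for all units $u$ and $g$ on all essentially smooth schemes mapping to $X$.
\end{lemma}

\begin{proof}
It suffices to show that $mh\alpha=0$ for some $m\geq1$, for then $n=2m$ works by (M3). By (M1) we may assume that $X=\Spec F$ for a field $F$.

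The Mayer--Vietoris sequence identifies $M_{-1}(F)$ with $H^1(\PP^1_F,M)$. Since $[t^2]=h[t]$, multiplication by $h$ corresponds to pullback along $t\mapsto t^2$. The maps $t\mapsto t^2+s$ form an $\A^1$-homotopy of endomorphisms of $\PP^1_F$, so $h\alpha$ is also the pullback of $\alpha$ along $t\mapsto t^2+1$. By (M2), the class $\alpha$ is supported at $0$. Thus $h\alpha$ is supported on $Z=\Spec F[t]/(t^2+1)$. The group $H^1_Z(\PP^1_F,M)\cong M_{-1}(Z)$ is torsion, so $h\alpha$ is torsion.
\end{proof}

We also need a weak form of the reciprocity law for curves.

\begin{lemma}\label{lemma:reciprocity}
Let $M$ be strictly $\A^1$-invariant. Let $C$ be a smooth connected affine curve over a field $F$ with trivial canonical bundle and smooth compactification $\overline C$. Let $a\in C(F)$ and $\beta\in M_{-1}(F(C))$. Assume that $\beta$ is unramified on $C\setminus\{a\}$, and that $\beta$ vanishes over the fraction field of the henselization at each point of $\overline C\setminus C$. Then $\beta$ is unramified at $a$.
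\end{lemma}

\begin{proof}
By the primitive element theorem there is a morphism $\iota\colon\overline C\to\Sigma=\PP^1_F\times\PP^1_F$ which is birational onto its image. The bundle $\omega_\Sigma$ is a square and $\omega_C$ is trivial. So $\omega_{\overline C}\otimes\iota^*\omega_\Sigma^{-1}$ has a nonzero rational section $e$ whose order at each point of $C$ is even.

Consider the element $\beta\otimes e$ of the Rost--Schmid complex of $\Sigma$. At a point $x\in C$ it has the form $\langle u\rangle\beta\otimes e_x$, where $e_x$ is a local generator and $u$ is a unit at $x$. Its twisted residue at $x$ therefore vanishes if and only if $\beta$ is unramified at $x$. Its twisted residues on $\overline C\setminus C$ vanish by assumption. By (M5), the differential of $\beta\otimes e$ is thus concentrated at the rational point $z=\iota(a)$, where it is given by the twisted residue at $a$. This element of $H^2_z(\Sigma,M)$ maps to zero in $H^2(\Sigma,M)$. Applying (M2) twice shows that $H^2_z(\Sigma,M)\to H^2(\Sigma,M)$ is bijective, so the residue at $a$ is zero.
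\end{proof}

\begin{dfn}\label{dfn:disc}
A \emph{disc} over a field $K$ is a noetherian scheme $S$ over $\A^1_K=\Spec K[t]$ which is a cofiltered limit of affine \'etale $\A^1_K$-schemes and has the following properties:
\begin{enumerate}
\item[(i)] The fibre of $S$ over $t=0$ is a single $K$-point $\sigma$;
\item[(ii)] For each $K$-scheme $T$ of finite type and each torsion \'etale sheaf $\Lambda$ on $T$, the map $H^*_{\et}(T,\Lambda)\to H^*_{\et}(T\times_KS,\Lambda)$ is bijective.
\end{enumerate}
A \emph{model} of $S$ is a morphism $S\to C$ over $\A^1_K$, where $C$ is a connected affine \'etale $\A^1_K$-scheme whose fibre over $0$ is a single $K$-point, again denoted by $\sigma$.
\end{dfn}

A disc is connected and regular of dimension one, and its base change to a finite extension of $K$ is a disc. The inverse of the map in (ii) is restriction to $T\times\sigma$. Every cohomology class on $S$ comes from a model. Indeed, it comes from some affine \'etale $\A^1_K$-scheme, and we can discard the components and the points over $0$ which do not meet the image of $S$. Models are geometrically connected because they have a rational point.

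The next two propositions show that discs have no reduced cohomology with coefficients in suitable contractions. In both proofs we use Condition~(ii) to construct a rational function whose divisor is prescribed modulo $n$, and then Lemma~\ref{lemma:powers} removes the unwanted residues.

\begin{prop}\label{prop:H0}
Let $S$ be a disc over $K$ and let $M$ be almost torsion. Then $M_{-2}(K)\to M_{-2}(S)$ is bijective.
\end{prop}

\begin{proof}
Let $C$ be a model and let $\alpha\in M_{-2}(C)$ satisfy $\alpha(\sigma)=0$. We have to show that $\alpha$ vanishes on $S$. Let $F$ be the function field of $S$ and let $a\in C(F)$ be the point given by $S\to C$. Note that $a\neq\sigma$. By (M1) it suffices to show that $\alpha(a)=0$. Choose $n$ by applying Lemma~\ref{lemma:powers} to the sheaf $M_{-1}$ and the section $\alpha$.

Let $J$ be the generalized Jacobian of $\overline C$ with respect to the reduced divisor $\overline C\setminus C$. It is a semi-abelian variety. The group $J(F)$ consists of the divisors of degree zero on $C_F$, modulo divisors of functions which take the value $1$ on $\overline C_F\setminus C_F$. Pull back the isogeny $n\colon J\to J$ along the map $S\to C\to J$ given by $x\mapsto x-\sigma$. This gives a $J[n]$-torsor on $S$ which is trivial at $\sigma$. By Definition~\ref{dfn:disc}(ii) it is trivial, so $a-\sigma\in nJ(F)$. Thus there are a divisor $D$ on $C_F$ and a function $f\in F(C)^\times$ with
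\[
\mathrm{div}(f)=a-\sigma+nD\qquad\text{and}\qquad f=1\text{ on }\overline C_F\setminus C_F.
\]

Let $\beta=[f]\alpha\in M_{-1}(F(C))$. By the choice of $n$, we may ignore $n$-th powers in $f$ when we compute $\beta$. At a point of $\overline C_F\setminus C_F$, the function $f$ is an $n$-th power in the henselization, so $\beta$ vanishes there. At a point of $C_F\setminus\{a,\sigma\}$, it is a unit times an $n$-th power, so $\beta$ is unramified. At $\sigma$ we have $\beta=[\pi^{-1}]\alpha$ for some uniformizer $\pi$, and the residue is $-\langle-1\rangle\alpha(\sigma)=0$. Finally, at $a$ we have $\beta=[\pi]\alpha$ for some uniformizer $\pi$, and the residue is $\alpha(a)$. The form $dt$ trivializes $\omega_C$, so Lemma~\ref{lemma:reciprocity} shows that $\alpha(a)=0$.
\end{proof}

In degree one, a single contraction is enough.

\begin{prop}\label{prop:H1}
Let $S$ be a disc over $K$ and let $M$ be almost torsion. Then $H^1(S,M_{-1})=0$.
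\end{prop}

\begin{proof}
Put $N=M_{-1}$. By (M4) it suffices to show that $H^1_x(C,N)\to H^1(S,N)$ is zero for each model $C$ and each closed point $x\in C$.

We first reduce to the case where $x$ is rational. Let $K'=\kappa(x)$ and identify $\Spec K'$ with a closed point $w$ of $\A^1_K\subseteq\PP^1_K$. For essentially smooth $K$-schemes $T$, (M2) gives maps
\[
\tau\colon H^1(T_{K'},N)\cong H^2_{w\times T}(\PP^1_K\times_KT,M)\to H^2(\PP^1_K\times_KT,M)\to H^1(T,N).
\]
They are compatible with pullback along $S\to C$ and are also defined with supports. Let $x'\in C(K')$ be the tautological point over $x$. Under purity, the map $\tau\colon H^1_{x'}(C_{K'},N)\to H^1_x(C,N)$ becomes the map $H^1_z(\PP^1_{K'},N)\to H^1(\PP^1_{K'},N)$ for a rational point $z$. It is therefore bijective. So it suffices to treat the point $x'$ of the model $C_{K'}$ of $S_{K'}$.

We now assume that $x$ is rational. Let $\pi=t-t(x)$ and let $Z\subseteq S$ be the preimage of $x$. This is a finite set of closed points, and $\pi$ is a uniformizer at each of them. We claim that for each $n\geq1$ there is a nonzero rational function $g$ on $S$ such that
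\begin{equation}\label{eqn:g}
(g/\pi)(z)=1\ \text{ for }z\in Z,\qquad n\mid\mathrm{ord}_z(g)\ \text{ for }z\notin Z.
\end{equation}

Let $\Gamma\subseteq C\times_KS$ be the graph of $S\to C$. The function $\delta=1\otimes t-t\otimes1$ is an equation of $\Gamma$ in a neighbourhood of $\Gamma$, so $1/\delta$ trivializes $\ca O(\Gamma)|_\Gamma$. The restriction of $\ca O(\Gamma)$ to $C\times\sigma$ is $\ca O(\sigma)$, which is trivial since $\sigma=\mathrm{div}(t)$. By Definition~\ref{dfn:disc}(ii), the class of $\ca O(\Gamma)$ in $H^2_{\et}(C\times_KS,\mu_n)$ is zero. The Kummer sequence gives a line bundle $\ca E$ with $\ca E^{\otimes n}\cong\ca O(\Gamma)$.

Regard $\ca E|_\Gamma$ as a line bundle on $S$. Its $n$-th power is trivialized by $1/\delta$. After tensoring $\ca E$ with the pullback of the inverse of this bundle, we may therefore assume that $\ca E|_\Gamma$ has a trivialization whose $n$-th power is $1/\delta$. Restricting to $x\times S$, we get a line bundle $\ca E_x$ on $S$, an isomorphism $\ca E_x^{\otimes n}\cong\ca O(Z)$, and a trivialization of $\ca E_x|_Z$ whose $n$-th power is $1/\pi$. Extend this trivialization to a nonzero rational section $s$ of $\ca E_x$. Then $s^{\otimes n}$ is a rational section of $\ca O(Z)$, hence a rational function. Its inverse $g$ satisfies \eqref{eqn:g}, which proves the claim.

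Finally, let $\alpha\in N_{-1}(K)\cong H^1_x(C,N)$, where we use the uniformizer $\pi$. Choose $n$ as in Lemma~\ref{lemma:powers} and $g$ as in \eqref{eqn:g}. The element $[g]\alpha$ is unramified outside $Z$. At $z\in Z$, the function $g/\pi$ is an $n$-th power in the henselization, so $\partial_z([g]\alpha)=\partial_z([\pi]\alpha)$ is the image of $\alpha$ in $N_{-1}(\kappa(z))$. Thus the pullback of $\alpha$ to $S$ is the boundary of $[g]\alpha$.
\end{proof}

\section{Henselian neighbourhoods of graded rings}\label{section:henselian}

Throughout this section, $B$ is a polynomial ring over $\Q$ in finitely many variables and $I\subseteq B$ is an ideal. We put $A=B/I$ and $X=\Spec A$. We let $Y$ be the spectrum of the henselization of $B$ along $I$, and we let $S$ be the spectrum of the henselization of $B[t]$ along $I[t]$. Henselization of pairs preserves noetherian rings and commutes with quotients \cite[Chapter ``More on Algebra'']{STACKS}. So $Y$ and $S$ are essentially smooth of finite dimension.

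The scheme $S$ is also the henselization of $Y\times\A^1$ along $X\times\A^1$. In particular it is a limit of affine \'etale schemes over $Y\times\A^1$. The projection $\pi\colon S\to Y$ maps each of the subschemes $t=0$ and $t=1$ isomorphically to $Y$. This defines sections $s_0,s_1\colon Y\to S$.

\begin{lemma}\label{lemma:fibres}
For every point $y\in Y$, the fibre $S_y$ of $\pi$ is a disc over $\kappa(y)$.
\end{lemma}

\begin{proof}
Only Condition~(ii) of Definition~\ref{dfn:disc} remains to be checked. Gabber's affine base change theorem \cite{GABBER} states that for a henselian pair, restriction to the closed subscheme is an isomorphism on \'etale cohomology with coefficients in any torsion sheaf. For a torsion \'etale sheaf $\ca F$ on $Y$, we apply it to $S$ and to $Y$. Together with homotopy invariance in characteristic zero \cite[Expos\'e~XV]{SGA4}, this gives
\[
H^*_{\et}(S,\pi^*\ca F)\cong H^*_{\et}(X\times\A^1,\ca F)\cong H^*_{\et}(X,\ca F)\cong H^*_{\et}(Y,\ca F).
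\]
So $\pi^*$ is an isomorphism on cohomology for all torsion sheaves on $Y$, hence for all bounded below complexes with torsion cohomology sheaves.

Let $T$ be of finite type over $\kappa(y)$, and let $g\colon T\to Y$ be the structure map. The smooth base change theorem \cite[Expos\'e~XVI]{SGA4} applies to $\pi$ by passage to the limit. For a torsion sheaf $\Lambda$ on $T$ we find
\[
H^*_{\et}(T\times_YS,\Lambda)\cong H^*_{\et}(S,\pi^*Rg_*\Lambda)\cong H^*_{\et}(Y,Rg_*\Lambda)\cong H^*_{\et}(T,\Lambda).\qedhere
\]
\end{proof}

Suppose that $\Gm$ acts on a sheaf $M$ by group automorphisms. For a line bundle $\ca L$ on $Y$, we write $M(\ca L)$ for the twist of $M$ by the associated $\Gm$-torsor, and we use the same notation on schemes over $Y$. The following theorem says that $S$ can serve as a cylinder on $Y$ for almost torsion coefficients. The idea is to filter $Y$ by codimension: a point of codimension $c$ supplies $c$ contractions, and these are exactly what \S\ref{section:discs} requires.

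\begin{thm}\label{thm:cylinder}
Let $M$ be an almost torsion sheaf with an action of $\Gm$, and let $\ca L$ be a line bundle on $Y$. Then
\[
\pi^*\colon H^j\bigl(Y,M(\ca L)\bigr)\to H^j\bigl(S,M(\ca L)\bigr)
\]
is bijective for $j\geq2$. If $M=M'_{-2}$ for an almost torsion sheaf $M'$, then it is bijective for all $j$.
\end{thm}

\begin{proof}
Filter the cohomology of $S$ by the supports $\pi^{-1}(Z)$, where $Z\subseteq Y$ is closed of codimension at least $c$. This finite filtration gives a spectral sequence
\[
E_1^{c,q}=\bigoplus_{y\in Y^{(c)}}H^{c+q}_{S_y}\bigl(S\times_Y\Spec\ca O_{Y,y},M(\ca L)\bigr)\Longrightarrow H^{c+q}\bigl(S,M(\ca L)\bigr).
\]
For each $y$, choose a generator of $\ca L$ at $y$ and a regular system of parameters of $\ca O_{Y,y}$. By purity, the summand indexed by $y$ is then $H^q(S_y,M_{-c})$.

The maps $\pi$ and $s_0$ exhibit the corresponding spectral sequence for $Y$ as a direct summand. The complementary summand converges to the cokernel of $\pi^*$. Its first page consists of sums of the groups
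\[
\mathrm{coker}\bigl(H^q(\kappa(y),M_{-c})\to H^q(S_y,M_{-c})\bigr).
\]
By Lemma~\ref{lemma:fibres}, each $S_y$ is a disc. So these groups vanish if $q=0$ and $c\geq2$ by Proposition~\ref{prop:H0}, if $q=1$ and $c\geq1$ by Proposition~\ref{prop:H1}, and if $q\geq2$ because $S_y$ has dimension one. This covers all terms with $c+q\geq2$. If $M=M'_{-2}$, the two propositions apply for every $c\geq0$.
\end{proof}

From now on we assume that the variables of $B$ have been given degrees in $\N$ and that $I$ is homogeneous. Every finitely generated $\N$-graded $\Q$-algebra $A$ arises in this way. The ring $B_0$ is the polynomial ring in the variables of degree zero, and $A_0=B_0/I_0$. Let $Y_0$ be the spectrum of the henselization of $B_0$ along $I_0$. The homomorphisms $B_0\to B\to B_0$ induce a closed immersion $e\colon Y_0\to Y$ with a retraction $p\colon Y\to Y_0$.

For coefficients whose twist comes from $Y_0$, the map $e^*$ is split surjective on cohomology. The relative group $H^j(Y,Y_0;-)$ is then simply the kernel of $e^*$. In the same way we define $\CH^i(Y,Y_0)$ as the kernel of $e^*$ on $\CH^i(Y)=H^i(Y,\KM_i)$.

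\begin{prop}\label{prop:vanishing}
With this notation, the following hold:
\begin{enumerate}
\item[(i)] If $M$ is an almost torsion sheaf with an action of $\Gm$ and $\ca L$ is the pullback of a line bundle on $Y_0$, then $H^j\bigl(Y,Y_0;M(\ca L)\bigr)=0$ for $j\geq2$;
\item[(ii)] The groups $\CH^i(Y,Y_0)$ are $\Q$-vector spaces.
\end{enumerate}
\end{prop}

\begin{proof}
We use the homotopy of Swan and Weibel. The homomorphism $B\to B[t]$ which multiplies an element of degree $d$ by $t^d$ sends $I$ into $I[t]$. It induces a morphism $\mu\colon S\to Y$ over $Y_0$ with $\mu s_1=\mathrm{id}$ and $\mu s_0=ep$. In each degree in which $\pi^*$ is bijective we have $s_0^*=s_1^*$, since both are inverse to $\pi^*$. In such a degree $p^*e^*$ is the identity, so the relative cohomology vanishes. Thus (i) follows from Theorem~\ref{thm:cylinder}. We also find that $H^j(Y,Y_0;M'_{-2})=0$ for all $j$ if $M'$ is almost torsion.

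For $m\geq1$, the kernel and the cokernel of multiplication by $m$ on $\KM_{i+2}$ are almost torsion. Since $(\KM_{i+2})_{-2}=\KM_i$ and contraction is exact, their double contractions are the kernel and the cokernel of $m$ on $\KM_i$. These two sheaves thus have no relative cohomology at all. So $m$ acts bijectively on $H^i(Y,Y_0;\KM_i)$, which proves (ii).
\end{proof}

\section{Projective modules and Chern classes}\label{section:chern}

By a \emph{motivic space} we mean an $\A^1$-invariant Nisnevich sheaf of spaces on smooth $\Q$-schemes. We extend it to essentially smooth schemes by filtered colimits. Its homotopy sheaves $\pi_j$ are strictly $\A^1$-invariant for $j\geq2$ \cite[Chapter~6]{MOREL}. We write $\BGL_r$ for the motivic classifying space and put
\[
\ca K_r=\prod_{i=1}^rK\bigl(\Z(i),2i\bigr).
\]
The $i$-th factor represents $\CH^i$. Its homotopy sheaves vanish below degree $i$, and $\pi_i$ is $\KM_i$. The first factor is $B\Gm$. The Chern classes define a map $c\colon\BGL_r\to\ca K_r$, whose homotopy fibre we denote by $\Phi_r$.

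We need two theorems from the literature. The first is affine representability \cite[Theorem~1]{AHW}, which goes back to \cite[Theorem~8.1]{MOREL}. It passes to limits of smooth affine schemes because both sides commute with filtered colimits of rings.

\begin{thm}[Morel, Asok--Hoyois--Wendt]\label{thm:representability}
For every smooth $\Q$-algebra $C$, the natural map $\V_r(C)\to\pi_0\bigl(\BGL_r(\Spec C)\bigr)$ is bijective.
\end{thm}

The second theorem is proved in \cite[\S5]{AFH}.

\begin{thm}[Asok--Fasel--Hopkins]\label{thm:spheres}
Over a field of characteristic zero in which $-1$ is a sum of squares, and for $r\geq2$, the map $\A^r\setminus0\to K(\Z(r),2r-1)$ given by a generator of $H^{2r-1}(\A^r\setminus0,\Z(r))\cong\Z$ induces isomorphisms on all $\A^1$-homotopy sheaves after tensoring with $\Q$.
\end{thm}

We use it in the following form.

\begin{lemma}\label{lemma:fibre}
The motivic space $\Phi_r$ is simply connected, and its homotopy sheaves are almost torsion.
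\end{lemma}

\begin{proof}
For $r=1$ the map $c$ is an equivalence. For every $r$, both $\BGL_r$ and $\ca K_r$ are connected with fundamental sheaf $\Gm$, and $c$ is an isomorphism on $\pi_1$.

Let $r\geq2$. The space $\BGL_{r-1}$ is the complement of the zero section in the universal bundle over $\BGL_r$. The Thom class of this bundle gives a nullhomotopy of $c_r$ on $\BGL_{r-1}$, and hence a map of fibre sequences
\[
\begin{matrix}
\A^r\setminus0&\longrightarrow&\BGL_{r-1}&\longrightarrow&\BGL_r\\
\downarrow&&\downarrow&&\downarrow\\
K(\Z(r),2r-1)&\longrightarrow&\ca K_{r-1}&\longrightarrow&\ca K_r.
\end{matrix}
\]
The Thom class restricts to a generator on each fibre, so the left vertical map is the one in Theorem~\ref{thm:spheres}. By induction on $r$ and the five lemma, $\pi_j(c)\otimes\Q$ is an isomorphism over $\Q(\sqrt{-1})$ for all $j\geq2$. Hence $\pi_j\Phi_r$ is almost torsion for $j\geq2$.

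It remains to see that $\pi_2(c)$ is surjective. For $r=2$, the diagram identifies it with the map induced on $\pi_1$ by the left vertical arrow. Up to sign, this is the canonical surjection $\pi_1(\A^2\setminus0)=\KMW_2\to\KM_2$. The general case follows since $\pi_2\ca K_2=\pi_2\ca K_r$.
\end{proof}

We return to the schemes $Y$ and $Y_0$ of \S\ref{section:henselian}. The next proposition is the classification theorem in terms of Chern classes.

\begin{prop}\label{prop:chern}
Let $\ca E_0$ be a vector bundle of rank $r$ on $Y_0$. For $1\leq i\leq r$, let $\xi_i\in\CH^i(Y)$ be a class with $e^*\xi_i=c_i(\ca E_0)$. Then there exists a vector bundle $\ca E$ of rank $r$ on $Y$ with $e^*\ca E\cong\ca E_0$ and $c_i(\ca E)=\xi_i$ for all $i$. It is unique up to isomorphism.
\end{prop}

\begin{proof}
We first arrange that the determinant comes from $Y_0$. The group of line bundles $\ca N$ on $Y$ with $e^*\ca N$ trivial acts on isomorphism classes of vector bundles by tensor product. It acts compatibly on tuples $(\xi_i)$, by substituting $z+c_1(\ca N)$ for $z$ in the polynomial $z^r+\xi_1z^{r-1}+\ldots+\xi_r$. This adds $rc_1(\ca N)$ to $\xi_1$. Since $\CH^1(Y,Y_0)$ is divisible by Proposition~\ref{prop:vanishing}(ii), we may assume that $\xi_1$ is the class of $\ca L=p^*\det\ca E_0$.

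Consider the map of spaces
\[
\theta\colon\BGL_r(Y)\longrightarrow\BGL_r(Y_0)\times_{\ca K_r(Y_0)}\ca K_r(Y)
\]
to the homotopy fibre product. The map $\ca K_r(Y)\to\ca K_r(Y_0)$ is a split surjection of infinite loop spaces, so it is surjective on fundamental groups at all base points. Hence the pair $(\ca E_0,(\xi_i))$ determines exactly one component of the target of $\theta$. By Theorem~\ref{thm:representability}, it suffices to show that the homotopy fibre of $\theta$ over this component is nonempty and connected.

This fibre is the space of lifts along $c$ of a given map $Y\to\ca K_r$ which extend a given lift on $Y_0$. We analyse it with the Moore--Postnikov tower of $c$; see \cite[Appendix~B]{MOREL} and \cite[\S6.1]{AF}. By Lemma~\ref{lemma:fibre}, the stages of this tower are twisted principal fibrations with fibres $K(M_j,j)$ for $j\geq2$, where $M_j=\pi_j\Phi_r$ is almost torsion. The twist is given by an action of $\pi_1\ca K_r=\Gm$ on $M_j$, and the relevant $\Gm$-torsor on $Y$ is the one defined by $\xi_1$. So at the $j$-th stage the obstruction to a relative lift lies in
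\[
H^{j+1}\bigl(Y,Y_0;M_j(\ca L)\bigr),
\]
and the homotopy classes of relative lifts form a torsor under
\[
H^j\bigl(Y,Y_0;M_j(\ca L)\bigr).
\]
Both groups vanish by Proposition~\ref{prop:vanishing}(i). Only finitely many stages matter, because $Y$ and $Y_0$ are limits of smooth schemes of dimension at most $\dim B$, which bounds their Nisnevich cohomological dimension. The space of lifts is therefore nonempty and connected.
\end{proof}

It remains to translate Chern classes into $K$-theory. We recall the statement.

\begin{cit}[Theorem~\ref{thm:classification}]
Let $A$ be an $\N$-graded $\Q$-algebra and let $r\geq1$. Then $P\mapsto(P_0,w_1(P),\ldots,w_r(P))$ is a bijection
\[
\V_r(A)\longrightarrow \V_r(A_0)\times\bigoplus_{i=1}^rK_0^{(i)}(A,A_+).
\]
\end{cit}

\begin{proof}[Proof of Theorem~\ref{thm:classification}]
Both sides commute with filtered colimits of graded rings. We may therefore assume that $A$ is finitely generated and choose $Y$ and $Y_0$ as in \S\ref{section:henselian}. For a henselian pair, reduction is a bijection on isomorphism classes of finitely generated projective modules \cite[Tag~0D4A]{STACKS}. Thus vector bundles on $Y$ correspond to projective $A$-modules, and $K_0(Y)\cong K_0(A)$ as $\lambda$-rings. The same holds for $Y_0$ and $A_0$, compatibly with $e$ and $p$.

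The Chern character $K_0(Y)\otimes\Q\to\bigoplus_i\CH^i(Y)\otimes\Q$ is an isomorphism, since this holds for smooth schemes \cite[Example~15.2.16]{FULTON}. It carries the part of weight $i$ to $\CH^i(Y)\otimes\Q$. The groups $K_0(A,A_+)$ and $\CH^i(Y,Y_0)$ are already $\Q$-vector spaces, by \cite{WEIBEL} and by Proposition~\ref{prop:vanishing}(ii). Taking kernels of $e^*$, we get isomorphisms
\[
\ch_i\colon K_0^{(i)}(A,A_+)\cong\CH^i(Y,Y_0).
\]

Fix $V\in\V_r(A_0)$ and put $a_i=p^*c_i(V)$. By Proposition~\ref{prop:chern}, the classes $b_i=c_i(P)-a_i$ define a bijection
\[
\{P\in\V_r(A)\mid P_0\cong V\}\cong\bigoplus_{i=1}^r\CH^i(Y,Y_0).
\]
Let $N_i$ be the Newton polynomial which expresses the $i$-th power sum in terms of elementary symmetric functions. Then
\[
\ch_i\bigl(w_i(P)\bigr)=\frac{N_i(a+b)-N_i(a)}{i!}=\frac{(-1)^{i-1}}{(i-1)!}\,b_i+f_i(b_1,\ldots,b_{i-1}),
\]
where the function $f_i$ depends only on $V$. It takes values in $\CH^i(Y,Y_0)$ because the kernel of $e^*$ is an ideal. This triangular system defines a bijection from the tuples $(b_1,\ldots,b_r)$ to the tuples $(w_1,\ldots,w_r)$, which proves the theorem.
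\end{proof}

\section{Cancellation and formal Laurent series rings}\label{section:applications}

We now deduce the remaining results of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:cancellation}]
In each part the condition is clearly necessary, so we prove that it is sufficient. Part~(i) is immediate from the injectivity in Theorem~\ref{thm:classification}.

For (ii) we may assume that $r\geq1$, since $\lambda^1(x)=x$. In terms of the $\gamma$-operations we have
\[
\gamma_z(x-r)=(1-z)^r\lambda_{z/(1-z)}(x).
\]
The hypothesis thus implies that $\gamma^i(x-r)=0$ for $i>r$. Choose a finitely generated graded subalgebra over which $V$, $x$, and the relation between them are defined. Over this subalgebra, $\gamma^i(x-r)$ vanishes as soon as $i$ exceeds the Krull dimension \cite[Chapter~V, \S3]{FULTON_LANG}. The finitely many remaining equations hold in a larger finitely generated graded subalgebra. So we may assume that $A$ is finitely generated, and we identify $K_0(A)$ with $K_0(Y)$ as before.

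By the splitting principle, the component of degree $i$ of $\ch(\gamma^i(x-r))$ is $c_i(x)$. Hence $c_i(x)$ vanishes in $\CH^i(Y)\otimes\Q$ for $i>r$. Proposition~\ref{prop:chern} gives a module $W$ of rank $r$ with $W_0\cong V$ and $c_i(W)=c_i(x)$ for $i\leq r$. Then $[W]$ and $x$ have the same rank and the same rational Chern classes in all degrees. It follows that $[W]-x$ is a torsion element of the $\Q$-vector space $K_0(A,A_+)$, so $[W]=x$.

For (iii), choose $V$ with $P_0\oplus V\cong Q_0$. By (ii) there is a module $W$ with $W_0\cong V$ and $[W]=[Q]-[P]$. By (i) we have $P\oplus W\cong Q$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:explicit}]
For $A=R[t]$, it is shown in \cite[Theorem~0.1]{NK} that $K_0^{(i)}(A,A_+)\cong T_i\otimes_\Q t\Q[t]$, where $T_1=R^+/R_{\mathrm{red}}$ and $T_{i+1}=H^i_{\mathrm{cdh}}(R,\Omega^i)$ for $i\geq1$. For the homogeneous coordinate ring $A$ of a smooth projective variety $X$, it is shown in \cite{CONES} that $K_0^{(1)}(A,A_+)=\Pic(A)\cong A^+/A$ and that
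\[
K_0^{(i+1)}(A,A_+)\cong\bigoplus_{m\geq1}H^i\bigl(X,\Omega_X^i(m)\bigr)
\]
for $i\geq1$. We insert these groups in Theorem~\ref{thm:classification}. The extended modules are exactly those for which all the $w_i$ vanish, which gives the last assertion of (i).
\end{proof}

For Theorem~\ref{thm:laurent} we start with the classical case, in which one of the two modules is extended. It holds over every ring.

\begin{lemma}\label{lemma:horrocks}
Let $W$ be a projective $R[t]$-module and let $V$ be a projective $R$-module. If $W$ and $V[t]$ become isomorphic over $R(\!(t^{-1})\!)$, then $W\cong V[t]$.
\end{lemma}

\begin{proof}
Put $s=t^{-1}$. We patch along the analytic isomorphism $R[s]\to R[\![s]\!]$, as in \cite[\S2]{ROY} and \cite[\S2]{SCHAEPPI}. This gives a projective $R[s]$-module $W'$ with $W'_s\cong W_t$ and $W'/sW'\cong V$. The modules $W$ and $W'$ glue to a vector bundle on $\PP^1_R$. By the theorem of Horrocks and Quillen \cite{QUILLEN}, a vector bundle on $\A^1_R$ which extends to $\PP^1_R$ is extended from $R$. So both $W$ and $W'$ are extended from their common fibre at $t=1$. This fibre is therefore isomorphic to $W'/sW'\cong V$.
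\end{proof}

The general case follows by applying cancellation twice, once over the formal Laurent series ring and once over $R$.

\begin{proof}[Proof of Theorem~\ref{thm:laurent}]
The implications $(i)\Rightarrow(ii)\Rightarrow(iii)\Rightarrow(iv)$ follow by scalar extension. We prove $(iv)\Rightarrow(i)$, and we write $R'=R(\!(t^{-1})\!)$.

Choose $Q'$ such that $Q\oplus Q'$ is free. Then $P\oplus Q'$ becomes free over $R'$, so it is free by Lemma~\ref{lemma:horrocks}. Hence $[P]=[Q]$ in $K_0(R[t])$.

Next, extend scalars along the $R$-algebra homomorphism $R[t]\to R'[u]$ which sends $t$ to $(1-u)t$. The two resulting modules have the same class in $K_0(R'[u])$, and their reductions at $u=0$ are isomorphic by (iv). By Theorem~\ref{thm:cancellation}(i) for the graded ring $R'[u]$, they are isomorphic. Setting $u=1$, we find that $R'\otimes_RP_0\cong R'\otimes_RQ_0$. Lemma~\ref{lemma:horrocks} now gives $P_0[t]\cong Q_0[t]$, so $P_0\cong Q_0$. Theorem~\ref{thm:cancellation}(i) for the graded ring $R[t]$ shows that $P\cong Q$.
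\end{proof}

\end{document}
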